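# Classification of Invariant Conformal Blocks in Large Genus beyond Semisimplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite ribbon category yields representations of all handlebody groups, and a modular category yields representations of all mapping class groups. We determine their invariant vectors in large genus without assuming semisimplicity. They are spanned by the correlators of certain simple commutative superalgebras, which we call *condensates*, together with the derivatives of these correlators along infinitesimal deformations. For mapping class groups, exactly the Lagrangian condensates contribute. The dimension of the space of invariants is eventually a quasi-polynomial in the genus, and its degree is the number of moduli of condensates. The higher cohomology groups have eventually quasi-polynomial dimension of at most this degree. As applications, we obtain the growth rate of the commutants of Lyubashenko's representations and a representation-theoretic criterion for a modular category to be a Drinfeld center up to a fermion. The main algebraic input is a Hilbert basis theorem for commutative algebras in an arbitrary braided finite tensor category.

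**Contents**

1. Introduction and summary
2. The algebra of coinvariants
3. The Hilbert basis theorem for braided finite tensor categories
4. Condensates and their correlators
5. The classification of invariants in large genus
6. Applications

## 1 Introduction and summary

This article determines, in all sufficiently large genera, the invariant vectors of the handlebody group and mapping class group representations built from a finite ribbon category. No semisimplicity is assumed.

Müller and Woike [MW22] proved that a consistent system of handlebody group representations, an *ansular functor*, is determined by its genus zero part. Brochier and Woike [BW] proved the same for modular functors. These theorems tell us which systems exist, but leave open what the individual representations look like. The first question about a representation is that of its invariants. For a category of the form $\mathcal C^{\mathrm{rev}}\boxtimes\mathcal C$, it is the question of the commutant.

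One supply of invariants is well understood. Suitable commutative algebras have *correlators*, which are invariant in every genus and compatible with sewing [FS, Wo24]. For unitary modular fusion categories, it is conjectured that in large genus the correlators of the finitely many Lagrangian algebras span all invariants, see [DS] and [Ba, Section 3.1]. In the non-semisimple setting of [MW22] and of logarithmic conformal field theory, no such finite answer is possible. The algebras move in continuous families, the number of invariants can grow with the genus, and superalgebras appear. We prove the statement that takes its place.

Let $k$ be an algebraically closed field of characteristic zero and $\mathcal C$ a finite ribbon category over $k$ with canonical coend $\mathbb F=\int^X X^\vee\otimes X$. Let $H_g$ be the handlebody of genus $g$ with one marked disk, and $\Sigma_g$ the complement of this disk in $\partial H_g$. We treat two situations at once:

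* **(H)** $\mathcal C$ is arbitrary and $G_g=\mathrm{Map}(H_g)$.
* **(S)** $\mathcal C$ is modular and anomaly-free, and $G_g=\mathrm{Map}(\Sigma_g)$.

In both, $G_g$ acts on the object $\mathbb F^{\otimes g}$, and hence on
$$V_g(Y)=\mathcal C(\mathbb F^{\otimes g},Y),\qquad Y\in\mathcal C .$$
For projective $Y$, this is the dual of a value of the ansular functor of $\mathcal C$. In situation (S), it is Lyubashenko's space of conformal blocks [Ly]. Its dimension is exponential in $g$.

Put $\mathcal C^s=\mathcal C\boxtimes\mathsf{sVect}$, with trivial twist on the second factor, and let $\Pi$ be the odd line.

**Definition 4.1.** A *condensate* of $\mathcal C$ is a simple commutative algebra $L$ in $\mathcal C^s$ with $\theta_L=\mathrm{id}$ whose category of modules is unimodular. It is *Lagrangian* if every local $L$-module is a direct sum of copies of $L$ and $\Pi L$.

A condensate, and more generally an infinitesimal family $\mathcal L$ of condensates (Definition 4.3), has correlators $\varphi_{\mathcal L,g}:\mathbb F^{\otimes g}\to\mathcal L$. Composing them with morphisms $\mathcal L\to Y$ extracts their values and their derivatives in the direction of the family. In situation (S), all families in the next theorem are required to be Lagrangian.

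**Theorem 5.3 (Classification of invariants).** *There is a genus $g_0$ such that, for all $g\ge g_0$ and all projective $Y$, the $G_g$-invariant vectors in $V_g(Y)$ are exactly the finite sums of vectors $\lambda\circ\varphi_{\mathcal L,g}$, where $\mathcal L$ is an infinitesimal family of condensates and $\lambda:\mathcal L\to Y$ is a morphism.*

Thus invariance in a single large genus, with no sewing constraint imposed, already forces a vector to come from algebras.

**The quantitative version of the main result.** The isomorphism classes of condensates, or of Lagrangian condensates in situation (S), form a constructible set $\mathcal M$. Let $\delta$ be its dimension. We write $f\asymp h$ if $f(g)/h(g)$ stays between two positive constants for large $g$.

**Theorem 5.5 (Growth of invariants and cohomology).** *For every $q\geq 0$ and every projective $Y$, the function $g\mapsto\dim H^q(G_g;V_g(Y))$ agrees for large $g$ with a quasi-polynomial of degree at most $\delta$, which is zero if $\mathcal M$ is empty. If $\mathcal M$ is not empty and $Y$ is a projective generator, then*
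$$\dim V_g(Y)^{G_g}\asymp g^{\delta}.$$

In particular, an anomaly-free modular category has invariant conformal blocks in infinitely many genera if and only if it has a Lagrangian condensate (Corollary 6.2). For an arbitrary modular category, the commutant of the mapping class group has polynomial dimension. Its degree is the number of moduli of Lagrangian condensates of $\mathcal C^{\mathrm{rev}}\boxtimes\mathcal C$ (Corollary 6.4). For a small quantum group $u_q(\mathfrak g)$, this degree is at least $\dim\mathfrak g$.

The results have limits. The genus $g_0$ is not effective, and the higher cohomology is bounded but not computed. For non-projective labels, closed surfaces included, the growth statement becomes an upper bound in degrees zero and one. Non-rigid Grothendieck-Verdier categories are not treated.

**Relation to earlier work.** The models for Theorem 5.3 are the stable classification of finite quotients of surface groups by Dunfield and Thurston [DT], and the theorem of Nebe, Rains and Sloane on Clifford-Weil invariants and self-dual codes [NRS]. The relation between algebras and reducibility of quantum representations is studied in [AF, RR]. For the $SO(3)$-theories at prime level, rigidity and homological stability are due to Godfard, see [Go] and [DGS]. All of this is semisimple. For a fusion category, $\mathcal M$ is finite and infinitesimal families are constant by separability, so Theorem 5.3 takes the form expected in [DS, Ba]. We are not aware of any earlier classification or growth result in the non-semisimple case.

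**The strategy for the proof.** The coinvariants $(\mathbb F^{\otimes g})_{G_g}$ for all $g$ form a graded commutative algebra $R$ in $\mathcal C$. It is an analogue of the ring of components of Ellenberg, Venkatesh and Westerland [EVW]. We also adapt their Koszul complex argument, see [BM] for polynomial growth in the case of Hurwitz spaces. To apply commutative algebra to $R$, we need the following result, which holds in every characteristic and is of independent interest.

**Theorem 3.3 (Hilbert basis theorem).** *Every finitely generated commutative algebra in the ind-completion of a braided finite tensor category is Noetherian.*

For symmetric categories, results of this kind are obtained in [CEO] under additional hypotheses. We show instead that the algebra is Morita equivalent to an algebra with a polynomial identity. The proof compares $n!$ with an exponential, an idea going back to Regev [Re] that was used for braided categories by Etingof and Penneys [EP].

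It remains to find the finite length quotients of $R$. Handle slides make the generator of $R$ behave like the integral of a normal Hopf subalgebra, similarly to the Kirby elements of [Vi]. This singles out a symmetric category of modules. Deligne's theorem, together with a deformation argument, then produces the family of condensates.

## 2 The algebra of coinvariants

In this section, we assemble the representations for all genera into one algebra and derive the relations that it satisfies. We refer to [EGNO] for finite tensor categories. Recall that the tensor product is exact, and that the projective objects are injective and form a tensor ideal. We write $\mathbf 1$ for the unit, $c$ for the braiding, $\theta$ for the twist and $\iota_X:X^\vee\otimes X\to\mathbb F$ for the structure maps of the coend.

The ansular functor of $\mathcal C$ assigns to $H_g$ the spaces $\mathcal C(Y,\mathbb F^{\otimes g})$, naturally in $Y$ [MW22, Section 6]. Hence $\mathrm{Map}(H_g)$ acts on $\mathbb F^{\otimes g}$. For projective $Y$, this space is the skein module of ribbon graphs in $H_g$ with a strand $Y$ entering through the marked disk, with its geometric action [MW24]. A graph crossing the standard meridian disks with colors $X_1,\dots,X_g$ represents a morphism $Y\to\bigotimes_i X_i^\vee\otimes X_i\to\mathbb F^{\otimes g}$. A second marked disk, through which a strand $N$ leaves, replaces $\mathbb F^{\otimes g}$ by $\mathbb F^{\otimes g}\otimes N$.

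A modular category is *anomaly-free* if its modular functor consists of linear representations compatible with gluing. This holds for modular Drinfeld centers [MSWY]. In situation (S), the action of $\mathrm{Map}(\Sigma_g)$ restricts to the above action of $\mathrm{Map}(H_g)$.

All groups $G_g$ are of type $FP_\infty$, see [Mc] for handlebody groups. We may therefore define objects of $\mathcal C$ and their sums by
$$M^q_g=H_q(G_g;\mathbb F^{\otimes g}),\qquad M^q=\bigoplus_{g\geq 0} M^q_g,\qquad R=M^0 .$$

**Lemma 2.1.** *The object $R$ is a graded commutative algebra in $\mathrm{Ind}\,\mathcal C$ with $\theta_R=\mathrm{id}$, generated by $R_1$. Each $M^q$ is a graded $R$-bimodule whose two actions correspond under the braiding and under its inverse. For projective $Y$, we have $H^q(G_g;V_g(Y))\cong\mathcal C(M^q_g,Y)$.*

*Proof.* Boundary connected sum gives homomorphisms $G_g\times G_h\to G_{g+h}$ that act factorwise on $\mathbb F^{\otimes g}\otimes\mathbb F^{\otimes h}$. This defines the products. The braiding of the two factors and the twist of $\mathbb F^{\otimes g}$ are given by mapping classes, and a group acts trivially on its own homology. The last assertion holds because $Y$ is injective. ∎

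Let $B$ be a commutative algebra in $\mathcal C^s$ with $\theta_B=\mathrm{id}$, and write $m$ for its iterated products. We call $v:\mathbb F\to B$ *invariant* if all the morphisms $\varphi_g=m\circ v^{\otimes g}$ are $G_g$-invariant. This means that $v$ extends to a homomorphism $R\to B$.

The group $\mathrm{Map}(\Sigma_g)$ is generated by $\mathrm{Map}(H_g)$ and the Dehn twist $t$ about a longitude of the first handle. Hence $v$ is invariant in situation (S) if and only if it is invariant in situation (H) and $v\circ t=v$.

The right $B$-modules form a monoidal category $\mathcal C^s_B$, with the left action defined through the braiding. A module is *local* if its action is unchanged by the double braiding. This is the case if its twist is the identity. For $N\in\mathcal C^s$, we denote by $N^{\mathrm{inv}}$ the super vector space $\mathcal C^s(\mathbf 1\oplus\Pi,N)$.

By the universal property of the coend, a morphism $v:\mathbb F\to B$ is the same as a natural family $\tilde e_X:X\to X\otimes B$ for $X\in\mathcal C$. The two are related by $v\circ\iota_X=(\mathrm{ev}_X\otimes\mathrm{id})(\mathrm{id}\otimes\tilde e_X)$. We extend $\tilde e$ to $\mathcal C^s$ by tensoring with $\Pi$. For a $B$-module $M$, let $e_M:M\to M$ be $\tilde e_M$ followed by the action.

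**Definition 2.2.** A $B$-module $N$ is *constant* for $v$ if, for all $X$, the morphism $e_{X\otimes N}$ equals $\tilde e_X\otimes\mathrm{id}_N$ followed by the left action of $B$ on $N$.

**Lemma 2.3.** *The assignment $v\mapsto e$ is a bijection from the morphisms $v$ for which $B$ is constant to the natural endomorphisms of the identity functor of $\mathcal C^s_B$ that commute with $\Pi$. For such $v$, a module $N$ is constant if and only if*
$$e_{M\otimes_BN}=e_M\otimes_B\mathrm{id}_N\quad\text{for all }M. \tag{2.1}$$
*The constant modules are closed under direct sums, subquotients, $\otimes_B$, tensoring with $\Pi$, and duals whenever these exist.*

*Proof.* If $B$ is constant, then $e_{X\otimes B}$ is the $B$-linear extension of $\tilde e_X$. Every module $M$ is a quotient of $M\otimes B$, so every $e_M$ is $B$-linear. Conversely, a natural endomorphism gives $\tilde e_X$ by restricting $e_{X\otimes B}$ to $X$, and naturality for $M\otimes B\to M$ recovers $e_M$.

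Definition 2.2 is (2.1) for free $M$, and the general case follows by right exactness. The closure properties are immediate, except for duals. If $N$ is constant, naturality gives
$$(\mathrm{id}\otimes\mathrm{ev}_N)(e_{M\otimes N^\vee}\otimes\mathrm{id}_N)=e_M\otimes\mathrm{ev}_N,$$
with tensor products over $B$. This forces $e_{M\otimes N^\vee}=e_M\otimes\mathrm{id}$. The other dual is treated with the coevaluation. ∎

Consider the solid torus with a second marked disk labeled $N$. Dragging this disk along a meridian and along a longitude gives automorphisms $a$ and $b$ of $\mathbb F\otimes N$, natural in $N$. Under $a$, the strand $N$ encircles the strand $X$ in the handle. Under $b$, it runs through the handle beside $X$. For suitable framings,
$$a\circ(\iota_X\otimes\mathrm{id})=(\iota_X\otimes\mathrm{id})(\mathrm{id}\otimes c_{N,X}c_{X,N}),$$
$$b\circ(\iota_X\otimes \mathrm{id})=c_{N,\mathbb F}\,(\mathrm{id}_N\otimes\iota_{X\otimes N})(\mathrm{coev}_N\otimes\mathrm{id}).$$
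Other framings change these by powers of $\theta_N$.

For a local $B$-module $N$, let $v_N:\mathbb F\otimes N\to N$ be $v$ followed by the action. The zigzag identity gives $v_N\, b\,(\iota_X\otimes\mathrm{id})=(\mathrm{ev}_X\otimes\mathrm{id})(\mathrm{id}\otimes e_{X\otimes N})$. Therefore
$$v_N\circ b=v_N\iff N\text{ is constant}. \tag{2.2}$$

**Proposition 2.4.** *Let $B$ be a finite length quotient of $R$, with its morphism $v:\mathbb F\to B$. Then $B$ is constant, and the image of every $e_M$ is a constant module with trivial twist.*

*Proof.* Drag a summand $H_r$ of $H_{1+r}$ along the longitude of the first handle. This mapping class acts on $\mathbb F\otimes\mathbb F^{\otimes r}$ by $b$, and it fixes $\varphi_{1+r}=v_B(\mathrm{id}\otimes\varphi_r)$. The images of the $\varphi_r$ span $B$, so $v_Bb=v_B$. By (2.2), $B$ is constant.

The Dehn twist about the meridian gives $\tilde e_X\theta_X=\tilde e_X$. Hence $\theta_Me_M=e_M$, so the image of $e_M$ has trivial twist and is local.

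It remains to show that the image $N$ of $e_{Y\otimes B}$ is constant, since every other image is a quotient of such an $N$. In $H_2$, drag one foot of the second handle along the longitude of the first. If the second handle carries the strand $Y$, this applies $b$ to $\mathbb F\otimes Y$. The morphism $\varphi_2$ applies $\tilde e_Y:Y\to N$, then $v_N$, and then closes the strand by $\mathrm{ev}_Y$. Closing the strand is a bijection on morphism spaces, so invariance of $\varphi_2$ says that $v_Nb=v_N$ on $\mathbb F\otimes\tilde e_Y(Y)$. Thus the equation of Definition 2.2 holds on $X\otimes\tilde e_Y(Y)$. Both of its sides are $B$-linear and $\tilde e_Y(Y)$ generates $N$, so it holds on $X\otimes N$. ∎

## 3 The Hilbert basis theorem for braided finite tensor categories

This section provides the commutative algebra that we need. In it, $\mathcal C$ may be any braided finite tensor category over an algebraically closed field. A reader interested only in the topology can take note of Theorem 3.3 and Proposition 3.4 and move on.

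We use the theorem of [CST] that an algebra in $\mathcal C$ without non-zero nilpotent ideals is a finite product of simple algebras, and that simple algebras are exact. We also use the following facts about a finitely generated algebra $E$ satisfying a polynomial identity, see [MR, Chapter 13] and [Br].

* Its simple modules have bounded finite dimension.
* Its Jacobson radical is nilpotent (Razmyslov, Kemer, Braun).
* If $E$ is semiprime, every non-zero ideal contains a non-zero central element (Rowen).
* The Gelfand-Kirillov dimension of $E/\mathrm{rad}\,E$ is the dimension of the constructible set of isomorphism classes of simple modules (Artin, Procesi).

Let $T=\bigoplus_{g\ge0}T_g$ be a graded commutative algebra in $\mathrm{Ind}\,\mathcal C$ with $T_0=\mathbf 1$, generated by $T_1\in\mathcal C$. By commutativity, its submodules are two-sided ideals. Fix a projective generator $P$ and put
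$$E=\mathrm{End}_T(P\otimes T)=\mathrm{Hom}(P,P\otimes T).$$
The functor $\mathrm{Hom}(P,-)$ is an equivalence from right $T$-modules to right $E$-modules. For a subobject $Y\subset T$, write $E(Y)=\mathrm{Hom}(P,P\otimes Y)$.

**Lemma 3.1.** *We have $E(Y)E(Y')=E(YY')$. The algebra $E$ is finitely generated and satisfies a polynomial identity.*

*Proof.* We may assume that $Y$ has finite length. A morphism $P\to P\otimes YY'$ lifts to $P\otimes Y\otimes Y'$, and the identity of the projective object $P\otimes Y$ is a sum of morphisms factoring through $P$. This proves the first claim. In particular, $E_0$ and $E_1$ generate $E$.

Put $X=P^\vee\otimes P$ and identify $E$ with $\mathrm{Hom}(X,T)$. Then
$$x_1\cdots x_n=m\circ(x_1\otimes\dots\otimes x_n)\circ\Delta_n,$$
where $\Delta_n:X\to X^{\otimes n}$ inserts coevaluations. By commutativity of $T$, for each $\sigma\in S_n$ there is a braid $\beta_\sigma\in\mathrm{End}(X^{\otimes n})$ with
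$$m\circ(x_1\otimes\dots\otimes x_n)\circ\beta_\sigma=m\circ(x_{\sigma(1)}\otimes\dots\otimes x_{\sigma(n)})$$
for all $x_i$. For large $n$, we have $\dim\mathrm{End}(X^{\otimes n})\le\mathrm{FPdim}(X)^{2n}<n!$. So there is a non-trivial relation $\sum_\sigma a_\sigma\beta_\sigma=0$, and $E$ satisfies $\sum_\sigma a_\sigma x_{\sigma(1)}\cdots x_{\sigma(n)}=0$. ∎

**Lemma 3.2.** *Simple $T$-modules have finite length in $\mathcal C$, and their annihilators are maximal ideals. The intersection $J$ of all maximal ideals is graded and nilpotent. If $J=0$ and $T_+\ne0$, there is a non-zero morphism $\mathbf 1\to T_n$ for some $n>0$.*

*Proof.* A simple module $M$ has finite length by Lemma 3.1. The quotient of $T$ by its annihilator embeds in $M^\vee\otimes M$, so it has finite length as well. This quotient has a faithful simple module, so a product of non-zero ideals in it is non-zero. By [CST], it is simple.

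Thus $J$ annihilates all simple modules, and $E(J)\subset\mathrm{rad}\,E$. By Lemma 3.1, $J$ is nilpotent. It is stable under the action of $k^\times$ that defines the grading, and is therefore graded.

Suppose that $J=0$. Let $\bar E$ be the quotient of $E$ that acts faithfully on $W=\mathrm{Hom}(P,T)$. The annihilator of $W$ is the intersection of the annihilators of the simple modules $\mathrm{Hom}(P,T/\mathfrak m)$, for $\mathfrak m$ maximal. Hence $\bar E$ is semiprime.

If $T_+\neq0$, then $\bar E_+\neq0$, so $\bar E_+$ contains a non-zero central element. We may take it to be homogeneous. It acts on $W$ as a non-zero module endomorphism of positive degree. The module endomorphisms of $T$ are the morphisms $\mathbf 1\to T$, which proves the last claim. ∎

**Theorem 3.3 (Hilbert basis theorem).** *Every finitely generated commutative algebra in $\mathrm{Ind}\,\mathcal C$ is Noetherian. If $M$ is a finitely generated graded $T$-module and $Y$ is projective, then $g\mapsto\dim\mathcal C(M_g,Y)$ is a quasi-polynomial for large $g$.*

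*Proof.* Every finitely generated commutative algebra is a quotient of an algebra $T$ as above, so it suffices to treat $T$. Call a graded ideal $I'$ an *elementary extension* of a graded ideal $I$ if $I'/I$ is

* finitely generated and nilpotent, or
* generated by a morphism $\mathbf 1\to(T/I)_n$ with $n>0$.

Let $\mathcal I$ be the set of ideals obtained from zero by finitely many elementary extensions. An elementary extension remains one after adding a fixed graded ideal to both terms. Hence $\mathcal I$ is directed. Let $I_\infty$ be its union.

Each $T_g$ has finite length, so any finite number of graded pieces of $I_\infty$ lie in a single member of $\mathcal I$. It follows that $T/I_\infty$ has no non-zero nilpotent graded ideal and receives no non-zero morphism from $\mathbf 1$ in positive degree. By Lemma 3.2, $I_\infty=T_+$. Then $T_1$ lies in a member of $\mathcal I$, and we obtain a chain of elementary extensions
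$$0=I_0\subset I_1\subset\dots\subset I_r=T_+ . \tag{3.1}$$

We prove both assertions for $T/I_j$ by descending induction on $j$. They are clear for $T/I_r=\mathbf 1$.

If $I_{j+1}/I_j$ is finitely generated and nilpotent, then every finitely generated $T/I_j$-module has a finite filtration with finitely generated $T/I_{j+1}$-modules as quotients. Both assertions follow.

Otherwise, $I_{j+1}/I_j$ is generated by an element $z$ of degree $n>0$, which is central in $E/E(I_j)$. A graded ring is Noetherian if its quotient by such an element is [ATV, Lemma 8.2]. The kernel and cokernel of $z$ on $M$ are then finitely generated $T/I_{j+1}$-modules. Since $\mathcal C(-,Y)$ is exact, the function $\dim\mathcal C(M_{g+n},Y)-\dim\mathcal C(M_g,Y)$ is eventually a quasi-polynomial. Hence so is $\dim\mathcal C(M_g,Y)$. ∎

We call a maximal ideal of $T$ *relevant* if it differs from $T_+$.

**Proposition 3.4.**

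1. *For large $g$, the object $T_g$ embeds into a finite product of algebras $T/\mathfrak m^n$ with $\mathfrak m$ relevant. These algebras have finite length.*
2. *If a relevant maximal ideal exists, the length of $T_g$ is $\asymp g^{d-1}$. Here $d$ is the dimension of the set of isomorphism classes of simple $T$-modules.*

*Proof.* We first show that a finitely generated graded module $N$ of infinite length has a simple quotient that is not annihilated by $T_+$. Choose the largest $j$ in (3.1) for which $N/NI_j$ has infinite length, and replace $N$ by this quotient. Then $I_{j+1}$ does not act nilpotently on $N$, so $I_{j+1}/I_j$ is generated by an element $z$ as above.

If $N(z-1)=N$, comparing degrees in $x=y(z-1)$ shows that every homogeneous $x\in\mathrm{Hom}(P,N)$ is annihilated by a power of $z$. This is impossible because $N$ is finitely generated. So $N/N(z-1)$ has a simple quotient, and $z$ acts on it as the identity.

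Let $K$ be the intersection of all $\mathfrak m^n$ with $\mathfrak m$ relevant. It is a graded ideal. The Rees algebra $\bigoplus_n\mathfrak m^n$ is finitely generated, hence Noetherian by Theorem 3.3. The usual Artin-Rees argument gives $K=K\cap\mathfrak m^n\subset K\mathfrak m$ for large $n$. Thus no simple quotient of $K$ has a relevant annihilator, and $K$ has finite length. This proves (1), because $T_g$ has finite length and $\mathfrak m$ is finitely generated.

The graded algebra $E$ is Noetherian with nilpotent radical, so it has the same Gelfand-Kirillov dimension as $E/\mathrm{rad}\,E$, namely $d$. Hence $\ell(g)=\mathrm{FPdim}\,T_g$ is eventually a quasi-polynomial of degree $d-1$. The inequality $\ell(g+1)\le\ell(1)\ell(g)$ shows that this degree is attained on every residue class. ∎

## 4 Condensates and their correlators

We return to a finite ribbon category in characteristic zero and construct the invariant vectors that occur in the classification. If $L$ is a simple commutative algebra in $\mathcal C^s$, then $\mathcal C^s_L$ is a finite tensor category of Frobenius-Perron dimension $\mathrm{FPdim}(\mathcal C^s)/\mathrm{FPdim}(L)$ [CST, SY]. Moreover, $\Pi L\not\cong L$, because an odd element of $L^{\mathrm{inv}}$ squares to zero.

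**Definition 4.1.** A *condensate* of $\mathcal C$ is a simple commutative algebra $L$ in $\mathcal C^s$ with $\theta_L=\mathrm{id}$ whose category of modules is unimodular. It is *Lagrangian* if every local $L$-module is a direct sum of copies of $L$ and $\Pi L$.

Here unimodular means that the projective cover of the module $L$ has socle $L$.

**Remark 4.2 (The number of moduli).** Condensates have bounded length. Identify $\mathcal C^s$ with the modules over a finite-dimensional algebra. Then the conditions of Definition 4.1 and the relation of isomorphism become first order conditions on finitely many matrices. By Chevalley's theorem, they are constructible.

The quotient of a constructible set by a constructible equivalence relation is again constructible. This defines the set $\mathcal M$ of isomorphism classes of condensates, Lagrangian ones in situation (S), and its dimension $\delta$. Concretely, $\delta$ is the largest dimension of an algebraic family in which each isomorphism class occurs only finitely often.

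**Definition 4.3.** Let $\mathcal L$ be a commutative algebra in $\mathcal C^s$ with $\theta_{\mathcal L}=\mathrm{id}$.

An $\mathcal L$-module is *trivial* if it is a quotient of $W\otimes\mathcal L$ for a super vector space $W$. A *norm* is a morphism $v:\mathbb F\to\mathcal L$ for which $\mathcal L$ is constant and every $e_M$ has trivial image. It is *non-degenerate* if $v(\mathbb F)$ generates the unit ideal.

We call $\mathcal L$ an *infinitesimal family of condensates* if

* the superalgebra $O=\mathcal L^{\mathrm{inv}}$ is local, with maximal ideal $\mathfrak n$, and $\mathcal L$ is free over $O$;
* the *special fiber* $L=\mathcal L/\mathfrak n\mathcal L$ is simple;
* $\mathcal L$ has a non-degenerate norm $v$.

The family is *Lagrangian* if $L$ is. Its *correlators* are $\varphi_{\mathcal L,g}=m\circ v^{\otimes g}$.

The families with $O=k$ are exactly the condensates. Indeed, let $L$ be simple and $Q$ the projective cover of $L$. A norm vanishes on all indecomposable projective modules other than $Q$ and $\Pi Q$. If it is non-zero, it maps the head of $Q$ onto the socle, so the module category is unimodular. Conversely, in the unimodular case the map $Q\to L\to Q$ and its shift by $\Pi$ define a norm. Naturality holds because their composites with non-invertible maps between indecomposable projectives vanish.

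**Proposition 4.4.** *Let $\mathcal L$ be an infinitesimal family with non-degenerate norm $v$. Then every norm of $\mathcal L$ is $\lambda v$ for an even element $\lambda\in O$, and $v$ is invariant in situation (H).*

*Proof.* A *cut system* consists of $g$ disjoint disks in $H_g$ that avoid the marked disk and cut $H_g$ into a ball. Suppose that each disk is co-oriented and decorated with a norm. We use these data to evaluate skeins with projective input $Y$.

By pulling a loop of the $Y$-strand through the disks, we may assume that each disk is crossed by a projective object $X$. The module $X\otimes\mathcal L$ is projective and $e_{X\otimes\mathcal L}$ has trivial image, so this endomorphism factors through some $W\otimes\mathcal L$. Cut the strand at the disk, and close the two ends with the resulting morphisms $X\to W\otimes\mathcal L$ and $W\to X\otimes\mathcal L$.

What remains is a graph in a ball, with extra legs labeled by super vector spaces and by $\mathcal L$. Contract the former in pairs and multiply the latter. All ways of doing this give the same morphism $Y\to\mathcal L$, because super vector spaces are transparent, $\mathcal L$ is commutative, and both have trivial twist.

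If we identify the cut system with the standard one and contract in the plane, the two closing morphisms recombine. We then obtain $m\circ(v_1\otimes\dots\otimes v_g)$, where the $v_i$ are the decorations. So the evaluation is a well-defined morphism $\mathbb F^{\otimes g}\to\mathcal L$ that depends only on the isotopy class of the decorated cut system.

Now replace one disk $D$ by a disk $D'$ disjoint from the system, such that we get a cut system again. Let $Z$ be the side of $D'$ in the cut-open ball that does not contain the marked disk. It is bounded by $D'$, one copy of $D$ and some copies of other disks. Co-orient $D'$ so that one of $D,D'$ points into $Z$ and the other points out, and give $D'$ the norm of $D$.

After the other disks have been closed off, the graph in $Z$ is a morphism of $\mathcal L$-modules $X\otimes\mathcal L\to W\otimes X'\otimes\mathcal L$. Here $X$ and $X'$ are the colors at the incoming and the outgoing disk. Since $e$ is natural and commutes with $\Pi$, it can be moved across this morphism. Hence the replacement does not change the evaluation.

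Let $v'$ be any norm. In $H_2$, take the standard disks $D_1,D_2$, decorated with $v,v'$. Choose a third disk $D_3$ such that the three bound a ball that avoids the marked disk and into which $D_1,D_2$ point. Three replacements give
$$(D_1^{\mathrm{in}},D_2^{\mathrm{in}})\to(D_3^{\mathrm{out}},D_2^{\mathrm{in}})\to(D_3^{\mathrm{out}},D_1^{\mathrm{out}})\to(D_2^{\mathrm{in}},D_1^{\mathrm{out}}),$$
where the first entry always carries $v$. Therefore
$$m\circ(v\otimes v')=m\circ(v''\otimes v), \tag{4.1}$$
where $v''$ is the evaluation with $v'$ on the reversed disk.

Extend $v$ and $v''$ to module maps $\mathbb F\otimes\mathcal L\to\mathcal L$. The first is surjective. By (4.1), the second sends the kernel of the first into the annihilator of $v(\mathbb F)$, which is zero. Hence $v''=\lambda v$ with $\lambda\in\mathrm{End}_{\mathcal L}(\mathcal L)$, and (4.1) gives $v'=\lambda v$. This proves the first claim.

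For $v'=v$ we find $\lambda=1$, so the evaluation with $v$ does not depend on co-orientations. Any two cut systems are connected by replacements of the above kind [Wa]. So the evaluation with $v$ on all disks is independent of the cut system, and hence invariant under $\mathrm{Map}(H_g)$. ∎

**Proposition 4.5.** *In situation (S), a non-degenerate norm $v$ of an infinitesimal family $\mathcal L$ is invariant if and only if $\mathcal L$ is Lagrangian.*

*Proof.* We have to decide when $vt=v$. The automorphisms $a$, $b$ and $\theta_N$ of $\mathbb F\otimes N$ generate the image $\pi$ of the group of all drags of the second disk. The group $\pi$ is normalized by $\mathrm{Map}(\Sigma_1)$, and it is also generated by $a$, $tat^{-1}$ and the central element $\theta_N$.

For every local module $N$, we have $v_Na=v_N$. Indeed, for projective $X$ the morphism $\tilde e_X$ factors through a trivial module, and trivial modules braid trivially with local ones.

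Suppose that $vt=v$. Passing to the special fiber, we may assume $\mathcal L=L$. For local $N$, the morphism $v_N$ is fixed by $a$ and by $t$, hence by $b\,\theta_N^j$ for some $j$. The computation leading to (2.2) shows that $e_{X\otimes N}$ and $e_{X\otimes L}\otimes_L\mathrm{id}_N$ have the same image. The first image is trivial. For suitable $X$, the second contains $N$ as a direct summand. So $N$ is trivial, and $L$ is Lagrangian.

Conversely, let $L$ be Lagrangian. We claim that all local $\mathcal L$-modules are trivial. Consider an extension of local modules with quotient $\mathcal L$ and kernel $L$ or $\Pi L$. It remains exact modulo $\mathfrak n$, because $\mathcal L$ is free over $O$. There it splits, and the retraction onto the kernel splits the original extension. Thus $N\mapsto N^{\mathrm{inv}}$ is exact on local modules, and $\dim N^{\mathrm{inv}}$ is the length of the module $N$. The submodule generated by $N^{\mathrm{inv}}$ has the same length, so it equals $N$. This proves the claim.

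Write $t=s\,t_0s^{-1}$ with $t_0$ the meridian twist, and put $v'=vs$. Since $v_{\mathcal L}$ is $\pi$-invariant, so is $v'_{\mathcal L}$. Invariance under $b$ says that $\mathcal L$ is constant for $v'$. Invariance under $a$ says that $e'_{X\otimes\mathcal L}$ is unchanged by the double braiding of $X$ with $\mathcal L$, so that its image is local. By the claim, $v'$ is a norm. Proposition 4.4 gives $vs=\lambda v$, and therefore
$$vt=\lambda\, v\,t_0s^{-1}=\lambda\, vs^{-1}=v. \qquad ∎$$

## 5 The classification of invariants in large genus

We now show that the correlators of Section 4 detect every finite length quotient of $R$ at a relevant maximal ideal. Combined with Section 3, this yields the main results.

Fix a relevant maximal ideal $\mathfrak m\subset R$ and $n\ge1$. Put $B=R/\mathfrak m^n$, $J=\mathfrak m/\mathfrak m^n$ and $A=B/J$, regarded as algebras in $\mathcal C^s$. Let $\mathcal D$ be the category of constant $B$-modules and $\mathcal D_A$ the subcategory of those annihilated by $J$. By Lemma 2.3 and Proposition 2.4, $\mathcal D_A$ is a tensor subcategory of $\mathcal C^s_A$. Since $\mathfrak m$ is relevant, $e$ does not vanish on all $A$-modules.

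Every $B$-module $Q$ has a largest quotient $Q_{\mathcal D}$ in $\mathcal D$, and $e_Q$ factors through a morphism $\bar e_Q:Q_{\mathcal D}\to Q$. Forming $Q_{\mathcal D}$ commutes with reduction modulo $J$. If $Q$ is projective, then $Q_{\mathcal D}$ is projective in $\mathcal D$.

Let $P$ be a projective generator of $\mathcal C^s$. We call a $B$-module $N$ *flat* if $P\otimes N$ is a projective $B$-module. In that case $N\otimes_B-$ is exact. Tensor products of flat modules are flat. We will use the following criterion:

$(*)$ *If $f:N\to N'$ is injective modulo $J$ and $N'$ is flat, then $f$ is injective and $N$ is flat.*

To prove it, note that $P\otimes f$ is, modulo $J$, an injection of projective $A$-modules, because $A$ is exact. So it splits modulo $J$. The retraction lifts to the projective module $P\otimes N'$, and its composite with $P\otimes f$ is invertible because $J$ is nilpotent.

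**Lemma 5.1.** *For every projective $B$-module $Q$, the morphism $\bar e_Q$ is injective and $Q_{\mathcal D}$ is flat. The category $\mathcal D$ is symmetric monoidal, with trivial twist.*

*Proof.* By $(*)$, it suffices to prove injectivity for $B=A$. We write $\otimes$ for $\otimes_A$. For $N\in\mathcal D_A$, adjunction gives $(Q\otimes N)_{\mathcal D}=Q_{\mathcal D}\otimes N$, and (2.1) gives $\bar e_{Q\otimes N}=\bar e_Q\otimes\mathrm{id}$.

Choose a projective module $Q'$ with an embedding $A\subset Q'_{\mathcal D}$. The induced monomorphism
$$Q_{\mathcal D}\to Q'_{\mathcal D}\otimes Q_{\mathcal D}=(Q'\otimes Q_{\mathcal D})_{\mathcal D}$$
splits, since projective objects of $\mathcal D_A$ are injective. It and its retraction lift to morphisms between the projective modules $Q$ and $Q'\otimes Q_{\mathcal D}$. By naturality of $\bar e$, both preserve the kernels of $\bar e$. Therefore
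$$\ker\bar e_Q=(A\cap\ker\bar e_{Q'})\otimes Q_{\mathcal D}.$$
The first factor is $0$ or $A$, independently of $Q$. It is not $A$, because $e\neq0$.

For general $B$, it follows that every object of $\mathcal D$ is a quotient of an image of $e$. By Proposition 2.4, it has trivial twist. As $\mathcal D$ is closed under $\otimes_B$, its double braiding is trivial as well. ∎

**Proposition 5.2.** *The algebra $B$ embeds into an infinitesimal family $\mathcal L$ of condensates in such a way that $v$ becomes a non-degenerate norm. Up to isomorphism, exactly one condensate contains $A$ and has $v$ as a norm.*

*Proof.* By Deligne's theorem [De], $\mathcal D_A$ is the category of super representations of a finite supergroup $\mathcal G$. Let $L\in\mathcal D_A$ be the algebra of functions on $\mathcal G$. It is simple, commutative, projective and injective in $\mathcal D_A$. Its modules in $\mathcal D_A$ are the sums of copies of $L$ and $\Pi L$.

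*(i) The object.* Let $Q$ be the projective cover of $L$ as a $B$-module, and put $\mathcal L=Q_{\mathcal D}$. This is a flat module with reduction $L$.

More generally, a flat module $N\in\mathcal D$ whose reduction is projective in $\mathcal D_A$ is projective in $\mathcal D$. Indeed, for its projective cover $Q'$, the surjection $Q'_{\mathcal D}\to N$ is an isomorphism modulo $J$, hence injective by $(*)$. In particular, $\mathcal L\otimes_B\mathcal L$ is projective in $\mathcal D$.

*(ii) The product.* Lift the product of $L$ to a morphism $\mu:\mathcal L\otimes_B\mathcal L\to\mathcal L$ and symmetrize it. Suppose that $\mu$ is associative modulo $J^i$, and put $I=J^i/J^{i+1}\in\mathcal D_A$. By flatness, its associator modulo $J^{i+1}$ is a morphism $L^{\otimes 3}\to L\otimes_AI$. As in ordinary deformation theory, this is a Harrison 3-cocycle.

The relevant complex is the even $\mathcal G$-invariant part of the Harrison complex $C^\bullet$ of the superalgebra $L$ with values in $L\otimes_A I$. This superalgebra is a finite product of exterior algebras, hence smooth. So the sequence
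$$0\to\mathrm{Der}(L,L\otimes_A I)\to C^1\to C^2\to\cdots$$
is exact. Its terms are equivariant $L$-modules, hence injective representations of $\mathcal G$, and the sequence remains exact after taking invariants.

Thus the associator is the coboundary of a symmetric 2-cochain. We lift this cochain by projectivity, symmetrize, and use it to correct $\mu$. After finitely many steps, $\mu$ is commutative and associative.

*(iii) The unit.* Let $N$ be injective in $\mathcal D_A$. An extension of $B$ by $N$ in $\mathcal D$ remains exact modulo $J$, because $B$ is flat. There it splits, so it splits already in $\mathcal D$. Hence
$$\mathrm{Ext}^1_{\mathcal D}(B\oplus\Pi B,N)=0 \tag{5.1}$$
for every $N\in\mathcal D$ that is filtered by injective objects of $\mathcal D_A$. This applies to $\mathcal LJ$, so the unit of $L$ lifts to some $u:B\to\mathcal L$. Multiplication by $u$ is invertible, and the preimage of $u$ under it is a unit for $\mu$. By $(*)$, the unit map $B\to\mathcal L$ is injective.

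*(iv) The family.* Every $\mathcal L$-module $N$ in $\mathcal D$ is filtered by copies of $L$ and $\Pi L$. By (5.1), the functor $N\mapsto N^{\mathrm{inv}}$ is exact on these modules. As in the proof of Proposition 4.5, $\dim N^{\mathrm{inv}}$ is the length of $N$, and $N$ is trivial.

It follows that $O=\mathcal L^{\mathrm{inv}}$ is local with maximal ideal $\mathfrak n=(\mathcal LJ)^{\mathrm{inv}}$, and that $\mathcal L/\mathfrak n\mathcal L=L$. The surjection $\mathrm{gr}_{\mathfrak n}O\otimes L\to\mathrm{gr}_{\mathfrak n}\mathcal L$ is an isomorphism by comparison of lengths. So $\mathcal L$ is free over $O$.

The module $\mathcal L$ is constant because it lies in $\mathcal D$. The images of $e$ on $\mathcal L$-modules lie in $\mathcal D$, so they are trivial. Thus $v$ is a norm. It is non-degenerate because it is non-zero in $A\subset L$.

*(v) Uniqueness.* Let $L'\supset A$ be a condensate with norm $v$. Then $L'$ is constant, so $L'\in\mathcal D_A$. By Lemma 5.1, every $L'$-module in $\mathcal D_A$ is a quotient of $\mathrm{im}(e_Q)\otimes_AL'=\mathrm{im}(e_{Q\otimes_AL'})$ for a projective $A$-module $Q$. It is therefore trivial.

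So $-\otimes_AL'$ is a super fiber functor on $\mathcal D_A$ that is the identity on $\mathsf{sVect}$, and its right adjoint sends the unit to $L'$. Such a functor is unique up to isomorphism [De]. Hence $L'\cong L$. ∎

**Theorem 5.3 (Classification of invariants).** *There is a genus $g_0$ such that, for all $g\ge g_0$ and all projective $Y$, the $G_g$-invariant vectors in $V_g(Y)$ are exactly the finite sums of vectors $\lambda\circ\varphi_{\mathcal L,g}$. Here $\mathcal L$ is an infinitesimal family of condensates, Lagrangian in situation (S), and $\lambda:\mathcal L\to Y$ is a morphism.*

*Proof.* These vectors are invariant by Propositions 4.4 and 4.5. Conversely, an invariant vector is a morphism $R_g\to Y$. By Propositions 3.4 and 5.2, for large $g$ finitely many correlators embed $R_g$ into a sum $\bigoplus_i\mathcal L_i$. In situation (S), the $\mathcal L_i$ are Lagrangian by Proposition 4.5. The morphism extends to this sum because $Y$ is injective. ∎

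The proof identifies $R_g$ with the image of $\mathbb F^{\otimes g}$ under the correlators. It therefore also determines the invariants $\mathcal C(R_g,Y)$ for non-projective $Y$. For the higher cohomology, we need one more finiteness statement.

**Proposition 5.4.** *Every $M^q$ is a finitely generated $R$-module.*

*Proof.* The group $G_g$ acts on a semi-simplicial set whose set of $(p-1)$-simplices is $G_g/G_{g-p}$ and whose face maps are given by braiding the handles. Its connectivity tends to infinity with $g$. See [RWW, Sections 5.6 and 5.7], which rely on [HV] for surfaces and on [HW] for handlebodies.

Take coefficients in $\mathbb F^{\otimes g}$. We obtain an augmented spectral sequence with
$$E^1_{p,q}=\mathbb F^{\otimes p}\otimes M^q_{g-p},\qquad p\ge0,$$
which converges to zero in any fixed total degree once $g$ is large. Summed over $g$, its $q$-th row is the complex $K_p=\mathbb F^{\otimes p}\otimes M^q$ with differential $d=\sum_i(-1)^{i-1}d_i$. Here $d_i$ braids the $i$-th factor to the right and lets it act on $M^q$.

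This is a complex of right $R$-modules. On $K_{p+1}=\mathbb F\otimes K_p$, we have $d=d_1-\mathrm{id}\otimes d$. So $d_1$ sends $\mathbb F\otimes Z$ to boundaries, where $Z\subset K_p$ denotes the cycles. By Lemma 2.1, $d_1(\mathbb F\otimes Z)=Z\cdot R_1$. Hence $R_+$ annihilates the homology of each row.

Assume inductively that $M^j$ is finitely generated for $j<q$. By Theorem 3.3, each homology object of such a row is finitely generated. As it is annihilated by $R_+$, it vanishes in large genus. For large $g$, no higher differential therefore hits $E^2_{0,q}=(M^q/R_+M^q)_g$, and this object is zero. So $M^q$ is generated in finitely many degrees, each of finite length. ∎

**Theorem 5.5 (Growth of invariants and cohomology).** *For every $q\geq 0$ and every projective $Y$, the function $g\mapsto\dim H^q(G_g;V_g(Y))$ agrees for large $g$ with a quasi-polynomial of degree at most $\delta$, which is zero if $\mathcal M$ is empty. If $\mathcal M$ is not empty and $Y$ is a projective generator, then $\dim V_g(Y)^{G_g}\asymp g^{\delta}$.*

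*Proof.* A point $L\in\mathcal M$ and a non-zero norm give a homomorphism $R\to L$. A product of non-zero ideals of its image is non-zero, because each of them generates the unit ideal of $L$. So the image is simple [CST], and the kernel is a relevant maximal ideal.

By Proposition 4.4, the norm is unique up to a scalar. Rescaling moves the kernel through an orbit of the grading action of $k^\times$. The stabilizer is finite, because the kernel is not graded. By Propositions 4.5 and 5.2, every relevant maximal ideal arises from exactly one point of $\mathcal M$.

Each maximal ideal is the annihilator of a finite, non-zero number of simple modules. All these correspondences are constructible, as in Remark 4.2. If $\mathcal M\neq\emptyset$, the set of simple $R$-modules thus has dimension $\delta+1$. By Proposition 3.4, the length of $R_g$ is $\asymp g^\delta$. If $\mathcal M=\emptyset$, then $R_g=0$ for large $g$.

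By Proposition 5.4, the length of $M^q_g$ is $O(g^\delta)$ in the first case and eventually zero in the second. The assertions now follow from Lemma 2.1 and Theorem 3.3. ∎

## 6 Applications

We first record what the growth theorem says for arbitrary labels. Then we turn to Drinfeld centers, commutants and examples.

**Corollary 6.1.** *For every $Y\in\mathcal C$ and $q\in\{0,1\}$, we have $\dim H^q(G_g;V_g(Y))=O(g^\delta)$. If $\mathcal M$ is empty, this group vanishes for large $g$. For $Y=\mathbf 1$, the same holds for the mapping class group of the closed handlebody or surface.*

*Proof.* Choose an exact sequence $0\to Y\to Y^0\to Y^1$ with $Y^0,Y^1$ projective. Then $V_g(Y)\subset V_g(Y^0)$, and the quotient embeds in $V_g(Y^1)$. The long exact cohomology sequence and Theorem 5.5 give the bounds. The closed group is a quotient of $G_g$, and inflation is injective in degrees zero and one. ∎

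**Corollary 6.2.** *For an anomaly-free modular category $\mathcal C$, the following are equivalent:*

1. *$\mathcal C$ has a Lagrangian condensate.*
2. *For a projective generator $P$, the space $V_g(P)$ has a non-zero invariant vector for every $g$.*
3. *For some $q$ and some projective $Y$, the group $H^q(\mathrm{Map}(\Sigma_g);V_g(Y))$ is non-zero for infinitely many $g$.*

*Proof.* The image of each correlator generates the unit ideal, so the correlators are non-zero. Hence (1) implies (2), and (2) clearly implies (3). Theorem 5.5 shows that (3) implies (1). ∎

**Remark 6.3 (Drinfeld centers).** Write a Lagrangian condensate as $L=L_0\oplus\Pi L_1$ with $L_0,L_1\in\mathcal C$. Then $L_0$ is simple. By [SY], its category $\mathcal B$ of local modules is non-degenerate, and $\mathcal C\boxtimes\mathcal B^{\mathrm{rev}}\simeq Z(\mathcal C_{L_0})$.

If $L_1=0$, then $\mathcal B$ is trivial and $\mathcal C$ is a Drinfeld center. Otherwise, $L_1$ is an invertible fermion in $\mathcal B$ that generates its own centralizer, and $\mathrm{FPdim}\,\mathcal B=4$. Conversely, the center of a spherical finite tensor category has the canonical Lagrangian algebra as a condensate. In this sense, the mapping class group representations alone detect whether $\mathcal C$ is a Drinfeld center up to a fermion.

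**Corollary 6.4.** *Let $\mathcal C$ be any modular category and $P$ a projective generator. Let $\delta$ be the number of moduli of Lagrangian condensates of $\mathcal C^{\mathrm{rev}}\boxtimes\mathcal C$. Then the commutant of the projective action of $\mathrm{Map}(\Sigma_g)$ on $V_g(P)$ has dimension $\asymp g^\delta$. The space $H^1(\mathrm{Map}(\Sigma_g);\mathrm{End}\,V_g(P))$ of first order deformations has dimension $O(g^\delta)$.*

*Proof.* By reflection equivariance [Wo25], the dual of $V_g(P)$ is the space of conformal blocks of $\mathcal C^{\mathrm{rev}}$ with label $P^\vee$. So $\mathrm{End}\,V_g(P)$ is the space of conformal blocks of $\mathcal C^{\mathrm{rev}}\boxtimes\mathcal C\simeq Z(\mathcal C)$ with label $P^\vee\boxtimes P$. The linear actions agree for $g\geq 3$, since the mapping class group is then perfect. The category $Z(\mathcal C)$ is anomaly-free [MSWY] and has the canonical Lagrangian condensate. Theorem 5.5 applies. ∎

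**Example 6.5.** Let $U$ be a vector space of dimension $n$. Let $\mathcal C$ be the symmetric category of supermodules over the exterior algebra $\Lambda U$, with trivial twist. Then $\mathcal C^s$ is the category of super representations of $\mathcal G=\Pi U\rtimes\mathbb Z_2$.

Its simple commutative algebras are the function algebras of $\mathcal G/\mathcal K$, where $\mathcal K=\Pi W$ or $\mathcal K=\Pi W\rtimes\mathbb Z_2$ for a subspace $W\subset U$. The module category is unimodular exactly when $\dim W$ is even. In situation (H), $\mathcal M$ therefore consists of two copies of each Grassmannian $\mathrm{Gr}(w,U)$ with $w$ even, and
$$\delta=\max_{w\text{ even}}w(n-w).$$

This growth can be seen directly in one summand. The object $\mathbb F^{\otimes g}$ is the function algebra of $\mathcal G^g$. It contains the summand $\Lambda(U^*\otimes k^g)$, on which the handlebody group acts through $GL_g(\mathbb Z)$. By skew Howe duality, the coinvariants of this summand are
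$$\bigoplus_{w\text{ even}}H^0\big(\mathrm{Gr}(w,U),\mathcal O(g)\big).$$

**Example 6.6.** Twisting the canonical algebra of $\mathcal C^{\mathrm{rev}}\boxtimes\mathcal C$ by a ribbon autoequivalence of $\mathcal C$ gives another Lagrangian condensate, and this condensate determines the autoequivalence. Let $\mathcal C$ be the modular category of modules over a small quantum group $u_q(\mathfrak g)$, with $q$ as in [DEN]. By that reference, the adjoint group of $\mathfrak g$ acts faithfully by braided autoequivalences. Being connected, it preserves the twist. Hence $\delta\ge\dim\mathfrak g$ in Corollary 6.4. While $V_g(P)$ has exponential dimension, its commutant has polynomial dimension, of degree at least $\dim\mathfrak g$.

## References

[AF] J. E. Andersen, J. Fjelstad. Reducibility of quantum representations of mapping class groups. arXiv:0806.2539.

[ATV] M. Artin, J. Tate, M. Van den Bergh. Some algebras associated to automorphisms of elliptic curves. In *The Grothendieck Festschrift I*, 1990.

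[Ba] A. Barbar. Automorphism-weighted ensembles from TQFT gravity. arXiv:2511.04311.

[BM] A. Bianchi, J. Miller. Polynomial stability of the homology of Hurwitz spaces. Preprint, 2023.

[Br] A. Braun. The nilpotency of the radical in a finitely generated PI ring. *J. Algebra* 89, 1984.

[BW] A. Brochier, L. Woike. A classification of modular functors via factorization homology. arXiv:2212.11259.

[CEO] K. Coulembier, P. Etingof, V. Ostrik. Commutative algebras in symmetric tensor categories. Preprint, 2023.

[CST] K. Coulembier, M. Stroiński, D. Tubbenhauer. Simple algebras and exact module categories. Preprint, 2025.

[De] P. Deligne. Catégories tensorielles. *Mosc. Math. J.* 2, 2002.

[DEN] A. Davydov, P. Etingof, D. Nikshych. Autoequivalences of tensor categories attached to quantum groups at roots of 1. In *Lie Groups, Geometry, and Representation Theory*, 2018.

[DGS] R. Detcherry, P. Godfard, R. Santharoubane. On the density and surjectivity of SO(3)-Witten-Reshetikhin-Turaev quantum representations. arXiv:2607.09633.

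[DS] A. Dymarsky, A. Shapere. TQFT gravity and ensemble holography. arXiv:2405.20366.

[DT] N. Dunfield, W. Thurston. Finite covers of random 3-manifolds. *Invent. Math.* 166, 2006.

[EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik. *Tensor Categories*. AMS, 2015.

[EP] P. Etingof, D. Penneys. Rigidity of non-negligible objects of moderate growth in braided categories. arXiv:2412.17681.

[EVW] J. Ellenberg, A. Venkatesh, C. Westerland. Homological stability for Hurwitz spaces and the Cohen-Lenstra conjecture over function fields. *Ann. of Math.* 183, 2016.

[FS] J. Fuchs, C. Schweigert. Consistent systems of correlators in non-semisimple conformal field theory. *Adv. Math.* 307, 2017.

[Go] P. Godfard. Rigidity of SU(2) and SO(3) quantum representations of mapping class groups at prime levels. arXiv:2511.19795.

[HV] A. Hatcher, K. Vogtmann. Tethers and homology stability for surfaces. *Algebr. Geom. Topol.* 17, 2017.

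[HW] A. Hatcher, N. Wahl. Stabilization for mapping class groups of 3-manifolds. *Duke Math. J.* 155, 2010.

[Ly] V. Lyubashenko. Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity. *Comm. Math. Phys.* 172, 1995.

[Mc] D. McCullough. Virtually geometrically finite mapping class groups of 3-manifolds. *J. Differential Geom.* 33, 1991.

[MR] J. C. McConnell, J. C. Robson. *Noncommutative Noetherian Rings*. AMS, 2001.

[MSWY] L. Müller, C. Schweigert, L. Woike, Y. Yang. The Lyubashenko modular functor for Drinfeld centers via non-semisimple string-nets. arXiv:2312.14010.

[MW22] L. Müller, L. Woike. Classification of consistent systems of handlebody group representations. arXiv:2201.07542.

[MW24] L. Müller, L. Woike. Admissible skein modules and ansular functors: a comparison. Preprint, 2024.

[NRS] G. Nebe, E. Rains, N. Sloane. *Self-Dual Codes and Invariant Theory*. Springer, 2006.

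[Re] A. Regev. Existence of identities in $A\otimes B$. *Israel J. Math.* 11, 1972.

[RR] I. Romaidis, I. Runkel. Mapping class group representations and Morita classes of algebras. arXiv:2106.01454.

[RWW] O. Randal-Williams, N. Wahl. Homological stability for automorphism groups. *Adv. Math.* 318, 2017.

[SY] K. Shimizu, H. Yadav. Commutative exact algebras and modular tensor categories. Preprint, 2024.

[Vi] A. Virelizier. Kirby elements and quantum invariants. *Proc. London Math. Soc.* 93, 2006.

[Wa] B. Wajnryb. Mapping class group of a handlebody. *Fund. Math.* 158, 1998.

[Wo24] L. Woike. The cyclic and modular microcosm principle in quantum topology. arXiv:2408.02644.

[Wo25] L. Woike. Reflection equivariance and the Heisenberg picture for spaces of conformal blocks. arXiv:2507.22820.
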